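\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\Q}{{\mathbb{Q}}}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\cM}{{\mathcal{M}}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title{Degree and dilatation on simply connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract} For every closed simply connected manifold and every $k$, we
find the exact exponent with which the degree of a self-map can grow in terms
of its dilatation of $k$-dimensional volume. The exponent is rational, being the
value of a linear programme attached to the minimal model, and when $k=1$ it is
the exponent in Gromov's problem of degree versus Lipschitz constant.
\end{abstract}
\maketitle

\section{Introduction}
On a closed oriented Riemannian $n$-manifold, a self-map with Lipschitz
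constant $L$ has degree at most~$L^n$. Spheres and tori carry maps that achieve
this order of growth. Gromov~\cite{G1}, \cite[Chapter~2]{G2} raised the problem
of how nearly it can be achieved on other manifolds. The infimum of those
$\alpha\geq0$ for which the degree is $O(L^\alpha)$ is now called the
{\em flexible exponent\/}. For three-manifolds it is studied
in~\cite{DLWWW,LSW}.

On a {\em formal\/} simply connected manifold, the flexible exponent is~$n$.
Berdnikov and Manin~\cite{BM} characterised the manifolds on which the order
$L^n$ is attained. Berdnikov, Guth, and Manin~\cite{BGM} proved that, on the
remaining formal ones, only a power of $\log L$ is lost.

On a {\em non-formal\/} simply connected manifold, the exponent is strictly less
than~$n$, by~\cite[Theorem~D]{BGM}. It can even be zero, for there are
{\em inflexible\/} manifolds~\cite{AL,CL}, all of whose self-maps have degree
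$0$ or~$\pm1$. Lower bounds are available when the minimal model has
{\em positive weights\/}~\cite[\S7]{BGM}, \cite{Ma}, but a flexible manifold
need not have them.

The same problem arises when length is replaced by $k$-dimensional volume.
This constraint is much weaker, since a map can stretch enormously in some
directions provided it compresses in others (see~\cite{Gu}).

Here we shall compute the exponent for all closed simply connected manifolds
and all~$k$. Among self-maps that expand $k$-dimensional volume by a factor of
at most $L^k$, the largest degree is $L^{\alpha_k+o(1)}$, where
\begin{equation}\label{alpha}
\alpha_k=\sup\frac{w_n}{\max_{k\leq j\leq n}(w_j/j)}.
\end{equation}
The supremum is over gradings of the minimal model by {\em non-negative\/}
weights, and $w_j$ is the largest weight on $H^j(M;\Q)$. This is
Theorem~\ref{main}. Along the way we find, in Theorem~\ref{iterates}, the
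optimal growth rate of each dilatation in the homotopy classes of the iterates
of an arbitrary self-map.

\subsection{Notation and terminology}
Throughout, $M$ is a closed, oriented, simply connected Riemannian manifold of
dimension $n\geq2$, and $1\leq k\leq n$. For a smooth map $f:M\to M$ we write
$$|f|_k=\sup_{x\in M}\|\Lambda^kd_xf\|^{1/k}.$$
Thus $|f|_1$ is the Lipschitz constant and $|f|_k^k$ is the
{\em $k$-dilatation\/}. The quantity under the supremum is the geometric mean of
the $k$ largest singular values. We have
$$|f|_1\geq|f|_2\geq\cdots\geq|f|_n\quad\mbox{and}\quad
|f\circ g|_k\leq|f|_k\,|g|_k.$$
The function to be estimated is
$$D_k(L)=\max\{|\deg f|:|f|_k\leq L\},\qquad L\geq1.$$

For continuous $f$, let $\rho_j(f)$ be its spectral radius on $H^j(M;\R)$,
taken to be zero if this space vanishes, and set
$$r_k(f)=\max\{1,\rho_k(f)^{1/k},\rho_{k+1}(f)^{1/(k+1)},\ldots,
\rho_n(f)^{1/n}\}.$$
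We fix a basis of $H_j(M;\Z)$ modulo torsion and write $\|f\|_j$ for the norm
of the matrix by which $f$ acts there. Iterates are denoted by~$f^m$. We use
the basic theory of minimal models~\cite{FHT,S} and of localisation~\cite{HMR}.

\section{Cellular maps}
Fix a smooth triangulation of~$M$ and a vertex~$v$. Write $M^j$ for the
$j$-skeleton, which is simply connected for $j\geq2$, and $C_j\supseteq Z_j$ for
the integral simplicial chains and cycles. A cellular map $u:M\to M$ induces
$u_j:C_j\to C_j$. We shall say that $u$ is {\em reduced\/} if $u(M^1)=\{v\}$. As
$M$ is simply connected, every self-map is homotopic to a reduced one.

In this section the constants $C$, and the bounds implied by the word `bounded,'
depend on $M$ and on our fixed choices but never on the map. Varying a chain map
within its homotopy class to make it economical is an idea familiar from Shub
and Sullivan~\cite{SS}.

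\begin{lemma}\label{move}
Let $u$ be reduced, let $j\geq1$, and let $s:C_j\to C_{j+1}$ be a homomorphism,
taking values in $Z_2$ if $j=1$. Then $u$ is homotopic to a reduced map $u'$
with
$$u'_j=u_j+\partial s,\qquad u'_{j+1}=u_{j+1}+s\partial,\qquad
u'_i=u_i\enskip\mbox{for all other }i.$$
\end{lemma}
\begin{proof}
The homotopy will be stationary on~$M^{j-1}$. If $j\geq2$, the Hurewicz theorem
gives $\pi_{j+1}(M^{j+1},M^j)=C_{j+1}$. On each $j$-simplex $\sigma$ we may
therefore deform $u$ within $M^{j+1}$, relative to $\partial\sigma$ and ending
in~$M^j$, so as to sweep out the chain~$s(\sigma)$. If $j=1$, then
$\pi_2(M^2)=Z_2$ and we can do the same by a homotopy that begins and ends with
the constant map.

Extend over the higher simplices $\tau$ in turn, by retracting $\tau\times[0,1]$
onto $(\tau\times\{0\})\cup(\partial\tau\times[0,1])$. The track of $\tau$ stays
in $M^{\dim\tau}$. The resulting chain homotopy is therefore $s$ in degree $j$
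and zero in other degrees.
\end{proof}

\begin{prop}\label{chains}
Every continuous $f:M\to M$ is homotopic to a reduced map $u$ with
$\|u_j\|\leq C(1+\|f\|_j)$ for all $j\geq1$.
\end{prop}
\begin{proof}
Let $B_j$ consist of the cycles that have a non-zero multiple which is a
boundary. Fix splittings
$$Z_j=B_j\oplus H_j\quad\mbox{and}\quad C_j=Z_j\oplus E_j.$$
Then $\partial:E_j\to B_{j-1}$ is injective with finite cokernel. Any chain map
preserves $B_j$ and~$Z_j$, and its block $H_j\to H_j$ is the induced map on
homology modulo torsion. It suffices to make all the other blocks bounded.

Start with any reduced $u$ homotopic to~$f$, so that $u_1=0$, and treat
$j=2,3,\ldots,n$ in order. As $s$ ranges over $\Hom(C_{j-1},H_j)$, we have
$\partial s=0$, whilst $s\partial$ ranges over a subgroup of finite index in
$\Hom(E_j,H_j)$. By Lemma~\ref{move} we can make the block $E_j\to H_j$ of $u_j$
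bounded without disturbing~$u_{j-1}$.

Next, as $s$ ranges over $\Hom(C_j,C_{j+1})$, the maps $\partial s$ form a
subgroup of finite index in $\Hom(C_j,B_j)$. So we can make all three blocks of
$u_j$ with values in $B_j$ bounded. The only other change is to $u_{j+1}$, which
has yet to be treated.

There remains the block $E_j\to E_j$. The equation
$\partial u_j=u_{j-1}\partial$ determines it linearly from the block
$B_{j-1}\to B_{j-1}$ of $u_{j-1}$, which is already bounded.
\end{proof}

\begin{lemma}\label{smoothing}
There is a smooth map $\psi:M\to M$ that sends each closed simplex into itself
and, for every~$j$, sends a neighbourhood of $M^j$ into~$M^j$.
\end{lemma}
\begin{proof}
Take a smooth partition of unity with supports in the open stars of the
vertices, and let $\psi(x)$ be the point whose barycentric coordinates are the
values of these functions at~$x$. If $x$ lies in the closed simplex~$\sigma$,
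then the functions belonging to vertices outside $\sigma$ vanish near~$x$. Hence
$\psi$ maps a neighbourhood of $x$ smoothly into~$\sigma$.
\end{proof}

Notice that linear interpolation joins $\psi$ to the identity through maps
preserving every simplex. In the next construction, as in~\cite{BGM}, each cell
contains a grid of small cubes that account for the chain map, and everything
else is sent to a lower skeleton.

\begin{prop}\label{cubes}
Every continuous $f:M\to M$ is homotopic to a smooth map $g$ such that
$g(M^j)\subseteq M^j$ for all $j$ and the following holds for $j\geq1$. If $x$
lies in an open $j$-simplex $\sigma$ and $g(x)\notin M^{j-1}$, then
\begin{equation}\label{diagonal}
\big\|d_xg|_{T_x\sigma}\big\|\leq C(1+\|f\|_j)^{1/j}.\end{equation}
\end{prop}
\begin{proof}
We first fix finitely many {\em models\/}. For $j\geq3$ these are maps
$(I^j,\partial I^j)\to(M^j,M^{j-1})$, where $I=[0,1]$, representing each
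$j$-simplex with each orientation. For $j=2$ they are maps
$(I^2,\partial I^2)\to(M^2,v)$, constant near the boundary, representing a basis
of $Z_2$ and its negatives. We may suppose the models to be smooth as maps
into~$M$: approximate continuous ones and then compose with~$\psi$.

Let $u$ be as in Proposition~\ref{chains} and let $\sigma$ be a $j$-simplex with
$j\geq2$. The chain $u_j(\sigma)$ is a sum of at most $b$ classes of models,
where $1\leq b\leq C(1+\|f\|_j)$. Place one closed cube for each summand in the
interior of~$\sigma$. These cubes can be disjoint and have side
$b^{-1/j}/C$.

We claim that $u|_\sigma$ is homotopic in $M^j$, relative to $\partial\sigma$,
to a map that is the corresponding rescaled model on each cube and takes the
rest of $\sigma$ into~$M^{j-1}$. For $j=2$, send the rest to $v$ and use
$\pi_2(M^2)=Z_2$. For $j\geq3$, the complement of the open cubes retracts onto
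their boundaries joined by arcs. Since $M^{j-1}$ is connected, the models extend
to some map of $\sigma$ taking this complement into~$M^{j-1}$. Its class in
$\pi_j(M^j,M^{j-1})=C_j$ is~$u_j(\sigma)$, so it is homotopic to $u|_\sigma$ as
a map of pairs. Inserting the resulting homotopy of $\partial\sigma$ into a
collar that misses the cubes proves the claim.

Apply the claim for $j=2,3,\ldots,n$ in order, extending the homotopies over
higher simplices as in Lemma~\ref{move}. This does not alter the chain map. We
continue to call the result~$u$. It is smooth on each of a finite family of
disjoint closed cubes. By the relative Whitney approximation theorem, there is a
smooth $u':M\to M$ that agrees with $u$ on all the cubes and is as uniformly
close to $u$ as we please. Take it so close that it is homotopic to $u$ and
$$u(x)\in M^j\enskip\Longrightarrow\enskip\psi(u'(x))\in M^j
\qquad\mbox{for all $x$ and $j$.}$$
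Set $g=\psi\circ u'$. Then $g$ preserves the skeleta. If $x$ lies in an open
$j$-simplex $\sigma$ and $g(x)\notin M^{j-1}$, then $u(x)\notin M^{j-1}$. Hence
$j\geq2$ and $x$ lies in one of the cubes in~$\sigma$. On this cube, $g$ is a
rescaled model followed by~$\psi$, and (\ref{diagonal}) follows.
\end{proof}

\section{Iteration}
The action on cohomology gives the following standard lower bound on dilatation.
\begin{lemma}\label{forms}
Every smooth $f:M\to M$ satisfies $r_k(f)\leq\max\{1,|f|_k\}$.
\end{lemma}
\begin{proof}
Norm $H^j(M;\R)$ by the infimum of the supremum norms of representative closed
forms. For $j\geq k$, the operator norm of $f^*$ is then at most
$|f|_j^j\leq|f|_k^j$, and so is its spectral radius.
\end{proof}

Proposition~\ref{cubes} gives no estimate at points that are sent to a lower
skeleton. An orbit, however, can pass through such points at most $n$ times.
This makes Lemma~\ref{forms} asymptotically sharp for all $k$ at once.

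\begin{thm}\label{iterates}
Let $f:M\to M$ be continuous and let $\epsilon>0$. There are an integer
$p\geq1$, a smooth map $g$ homotopic to $f^p$, and a constant $K$ such that
\begin{equation}\label{growth}
|g^m|_k\leq K\big((1+\epsilon)\,r_k(f)\big)^{pm}
\quad\mbox{for all $m\geq0$ and all $k$.}\end{equation}
Consequently,
$$\lim_{m\to\infty}\Big(\inf_{h\simeq f^m}\max\{1,|h|_k\}\Big)^{1/m}=r_k(f).$$
\end{thm}
\begin{proof}
By the spectral radius formula we can choose $p$ so that
$$C(1+\|f^p\|_j)^{1/j}\leq\big((1+\epsilon)\max\{1,\rho_j(f)^{1/j}\}\big)^p
\quad\mbox{for }1\leq j\leq n,$$
where $C$ is the constant in~(\ref{diagonal}). Let $g$ be obtained by applying
Proposition~\ref{cubes} to~$f^p$, and put $K=\max\{1,|g|_1\}^n$.

Fix $m$ and~$k$. For $0\leq i\leq m$, let $\sigma_i(x)$ be the open simplex
containing $g^i(x)$, and let $j_i(x)$ be its dimension. The functions $j_i$ are
lower semicontinuous and take finitely many values. Hence they are all locally
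constant on a dense open set, and so are the~$\sigma_i$. By continuity, it is
enough to estimate $\Lambda^kd_xg^m$ at a point $x$ of this set. At such a
point,
$$d_xg^i(T_xM)\subseteq T_{g^i(x)}\sigma_i\quad\mbox{and}\quad
n\geq j_0\geq j_1\geq\cdots\geq j_m\geq0.$$

If $j_m<k$, then $\Lambda^kd_xg^m=0$. Otherwise $j_i\geq k$ for all~$i$. When
$j_{i+1}=j_i$, the restriction of $dg$ to $T_{g^i(x)}\sigma_i$ has norm at most
$((1+\epsilon)r_k(f))^p$, by~(\ref{diagonal}). There are at most $n$ other
values of~$i$, and for these the norm is at most~$|g|_1$. The chain rule
gives~(\ref{growth}).

For the final assertion we may suppose $f$ smooth. If $0\leq i<p$, then
$f^{pm+i}$ is homotopic to $g^m\circ f^i$, so the upper limit is at most
$(1+\epsilon)r_k(f)$. The reverse inequality follows from Lemma~\ref{forms},
since $r_k(f^m)=r_k(f)^m$.
\end{proof}

\section{Weightings}
It remains to determine how large $\deg f$ can be relative to~$r_k(f)$. Let
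$M\to P$ be the $n$th stage of the Postnikov tower and let $\cM$ be the minimal
model of $P$ over~$\Q$. It is freely generated by finitely many elements of
degrees $2,\ldots,n$, and $H^j(\cM)=H^j(M;\Q)$ for $j\leq n$.

By a {\em weighting\/} we shall mean a decomposition
$$\textstyle\cM=\bigoplus_{w\in\Z}\cM_w,\qquad
\cM_w\cM_{w'}\subseteq\cM_{w+w'},$$
into graded subcomplexes, such that no negative weight occurs in $H^j(\cM)$ for
$j\leq n$. We write $w_j$ for the largest weight in $H^j(\cM)$, or $0$ if this
space vanishes. The number $\alpha_k=\alpha_k(M)$ is now defined
by~(\ref{alpha}), the supremum being over weightings with $w_n>0$. If there are
none, we put $\alpha_k=0$.

\begin{lemma}\label{nonnegative}
For any weighting, $\cM$ has free generators that are homogeneous in both
degree and weight, and all their weights are non-negative.
\end{lemma}
\begin{proof}
Take a homogeneous basis of a homogeneous complement to the decomposable
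elements. Suppose that $y$ is a generator of least degree among those of
negative weight. Then $dy$ is a polynomial in generators of non-negative weight,
so $dy=0$. By minimality $y$ is not exact. This gives a cohomology class of
negative weight and degree at most~$n$, a contradiction.
\end{proof}

The automorphisms of $\cM$ form a linear algebraic group $G$ over~$\Q$. It has a
maximal torus $T$ defined over~$\Q$, and all maximal tori are conjugate over an
algebraically closed field~\cite[18.2 and 11.3]{B}. Let $\Phi_j$ be the set of
characters of $T$ that occur in $H^j(M;\overline\Q)$. The set $\Phi_n$ has just
one element,~$\chi_n$.

\begin{prop}\label{programme}
The number $\alpha_k$ is the maximum of $\langle\chi_n,\xi\rangle$ over real
linear combinations $\xi$ of cocharacters of\/ $T$, subject to
\begin{equation}\label{constraints}
\begin{array}{ll}
\langle\chi,\xi\rangle\geq0&\mbox{for }\chi\in\Phi_j,\enskip1\leq j\leq n,\\
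\langle\chi,\xi\rangle\leq j&\mbox{for }\chi\in\Phi_j,\enskip k\leq j\leq n.
\end{array}\end{equation}
It is rational and, if it is non-zero, the supremum in {\rm(\ref{alpha})} is
attained.
\end{prop}
\begin{proof}
The programme has integral coefficients, admits $\xi=0$, and is bounded above
by~$n$. Its maximum $\mu$ is therefore attained at a rational point.

Decompositions of $\cM$ by weight correspond to cocharacters of $G$ defined
over~$\Q$. Given a weighting with $w_n>0$, conjugate its cocharacter into $T$
and divide by $\max_{j\geq k}(w_j/j)$. The result
satisfies~(\ref{constraints}), so $\alpha_k\leq\mu$.

Conversely, the Galois group of $\Q$ acts on the cocharacters of $T$ through a
finite quotient and preserves the programme. Averaging a rational optimal point
gives an invariant one. A positive multiple of this is a cocharacter defined
over~$\Q$, and hence a weighting. If $\mu>0$, this weighting has $w_n>0$ and its
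ratio in (\ref{alpha}) is at least~$\mu$.
\end{proof}

\begin{prop}\label{upper}
Every continuous $f:M\to M$ satisfies $|\deg f|\leq r_k(f)^{\alpha_k}$.
\end{prop}
\begin{proof}
We may suppose that $|\deg f|\geq2$. By Poincar\'e duality $f^*$ is injective on
$H^*(M;\Q)$. Thus $f$ is a rational equivalence and is represented by an
automorphism $\phi$ of~$\cM$. The eigenvalues of $\phi$ are products of its
finitely many eigenvalues on the indecomposables. They are therefore non-zero
and lie in a finite Galois extension $F$ of~$\Q$. Write $\mathrm{N}$ for the
norm from $F$ to~$\Q$.

The generalised eigenspaces of $\phi$ in $\cM\otimes F$ are subcomplexes, and
the product of those for $\lambda$ and $\lambda'$ lies in that
for~$\lambda\lambda'$. For a positive integer~$q$, define a homomorphism
$\nu_q:\Q^\times\to\Z$ by
$$\nu_q(-1)=0\quad\mbox{and}\quad\nu_q(p)=\lfloor q\log p\rfloor
\enskip\mbox{for each prime }p.$$
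Give the generalised $\lambda$-eigenspace the weight
$\nu_q(\mathrm{N}\lambda)$. Conjugate eigenvalues receive the same weight, so
this decomposition is defined over~$\Q$. The eigenvalues on $H^j(M;\Q)$ are
algebraic integers, so their weights are non-negative. We have obtained a
weighting.

For each $x\in\Q^\times$ we have $\nu_q(x)/q\to\log|x|$ as $q\to\infty$.
Moreover, the conjugates of an eigenvalue on $H^j(M;\Q)$ are again eigenvalues
there. Therefore
$$\lim_{q\to\infty}\frac{w_n}{q}=[F:\Q]\log|\deg f|,\qquad
\lim_{q\to\infty}\frac{w_j}{jq}\leq[F:\Q]\log r_k(f)$$
for $k\leq j\leq n$. For large $q$ we have $w_n>0$, whence
$w_n\leq\alpha_k\max_{j\geq k}(w_j/j)$. Dividing by $q$ and passing to the
limit gives the result.
\end{proof}

\section{Realisation}
Fix a weighting. For a non-zero integer $t$, let $\theta_t$ be the automorphism
of $\cM$ that multiplies $\cM_w$ by~$t^w$. We use the same symbol for the
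induced self-equivalence of the rationalisation~$P_\Q$. When all generators
have positive weight, $\theta_t$ is realised by a genuine map for sufficiently
divisible~$t$ (see \cite{BMSS,Ma}). Divisibility is of no help in weight zero,
so we shall instead take $t$ coprime to all the troublesome primes. For
$N\geq2$, write $\Z_{(N)}$ for the ring of rationals with denominator coprime
to~$N$, and $P_{(N)}$ for the corresponding localisation.

\begin{prop}\label{realisation}
For any weighting there are an integer $t\geq2$ and a map $f:M\to M$ that acts
by $t^w$ on the part of $H^*(M;\Q)$ of weight~$w$, for every~$w$.
\end{prop}
\begin{proof}
Lemma~\ref{largeprimes} below provides $N$ such that every $\theta_t$ comes from
a self-map of~$P[1/N]$. Take a prime $p$ not dividing~$N$. On
$\pi_j(P_\Q)$, the map $\theta_p$ is diagonalisable with powers of $p$ as
eigenvalues. It therefore carries some $\Z_{(N)}$-lattice onto itself. By
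Lemma~\ref{smallprimes} below, there is a power $t=p^m$, with $m\geq1$, for
which $\theta_t$ also comes from a self-map of~$P_{(N)}$.

Now $P$ is the homotopy pullback of
$$P[1/N]\longrightarrow P_\Q\longleftarrow P_{(N)},$$
so these two maps give a self-map of $P$ with rationalisation~$\theta_t$. The
fibre of $M\to P$ is $n$-connected and $\dim M=n$. Hence the composite
$M\to P\to P$ lifts to a map $f:M\to M$, as required.
\end{proof}

The first lemma uses polynomial forms of bounded degree, a device for
controlling denominators that goes back at least to~\cite{Mi}.

\begin{lemma}\label{largeprimes}
There is an integer $N\geq2$ such that, for every non-zero integer~$t$, the map
$\theta_t$ is the rationalisation of a self-map of $P[1/N]$.
\end{lemma}
\begin{proof}
Recall that $P_\Q$ may be taken to be the simplicial set $\langle\cM\rangle$
whose $q$-simplices are the homomorphisms of differential graded algebras from
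$\cM$ to the rational polynomial forms on~$\Delta^q$. List generators
$y_1,\ldots,y_s$ as in Lemma~\ref{nonnegative} in order of degree. Choose
integers $\delta_i>\deg y_i$ successively, so that
$\delta_{i_1}+\cdots+\delta_{i_l}\leq\delta_i$ whenever $y_{i_1}\cdots y_{i_l}$
occurs in~$dy_i$. Let $R=\Z[1/N_0]$ contain the coefficients of every $dy_i$ and
every~$1/\delta_i!$.

For $\delta$ equal to one of the~$\delta_i$, let $\Omega_\delta^a$ be the
simplicial $R$-module of $a$-forms with coefficients in $R$ and of total degree
at most $\delta$ in the barycentric coordinates and their differentials. Let
${\mathcal Z}_\delta^a$ consist of the closed ones. The radial homotopy operator
at a vertex preserves total degree and divides only by integers not
exceeding~$\delta$. So ${\mathcal Z}_\delta^0=R$ and there are exact sequences
\begin{equation}\label{poincare}
0\to{\mathcal Z}_\delta^a\to\Omega_\delta^a\xrightarrow{\,d\,}
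{\mathcal Z}_\delta^{a+1}\to0.\end{equation}

Let $U_q$ be the module of functions $\{0,\ldots,q\}\to R$, regarded as affine
functions on~$\Delta^q$. Homogenising polynomials identifies $\Omega_\delta^a$
with $\operatorname{Sym}^{\delta-a}U\otimes\Lambda^a(U/R)$. Multiplication by
the monotone maps $\{0,\ldots,q\}\to\{0,1\}$ is a linear simplicial homotopy on
$U$ between zero and the identity. Applying it to the first factor shows that
$\Omega_\delta^a$ is contractible for $a<\delta$. It follows from
(\ref{poincare}) that ${\mathcal Z}_\delta^j$ is a $K(R,j)$ for $j\leq\delta$,
and that its inclusion among all closed rational $j$-forms induces $R\subset\Q$
on~$\pi_j$.

Let $X\subset\langle\cM\rangle$ consist of the homomorphisms sending each $y_i$
into~$\Omega_{\delta_i}^{\deg y_i}$. Adjoining the generators one at a time
exhibits $X$ as a tower of fibrations, each pulled back from one of the
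surjections in~(\ref{poincare}). Compare this with the corresponding tower
for~$\langle\cM\rangle$. We see that $X$ is simply connected, that its homotopy
groups are finitely generated over $R$ and vanish above degree~$n$, and that
$X\to\langle\cM\rangle$ is a rationalisation. Since the weights are
non-negative, $X$ is preserved by every~$\theta_t$.

Finally, $M$ is a finite complex, so $M\to\langle\cM\rangle$ factors up to
homotopy through $X[1/N]$ for some multiple $N\geq2$ of~$N_0$. The induced map
$P\to X[1/N]$ is a rational equivalence. Only finitely many finitely generated
homotopy groups are involved, so after enlarging $N$ it gives an equivalence
$P[1/N]\simeq X[1/N]$. No choice has depended on~$t$.
\end{proof}

The second lemma is a local version of the commensurability argument of
Sullivan~\cite[\S10]{S} and Wilkerson~\cite{W}.

\begin{lemma}\label{smallprimes}
Let $\theta$ be a self-equivalence of $P_\Q$ that carries some
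$\Z_{(N)}$-lattice in each $\pi_j(P_\Q)$ onto itself. Then a positive power of
$\theta$ is the rationalisation of a self-equivalence of~$P_{(N)}$.
\end{lemma}
\begin{proof}
We work up the Postnikov stages $Y_j$ of~$P_{(N)}$, replacing $\theta$ by a power
whenever convenient. The stage $Y_1$ is a point. Suppose that the map induced by
$\theta$ on $(Y_{j-1})_\Q$ comes from a self-equivalence $h$ of~$Y_{j-1}$, and
put $\pi=\pi_j(Y_j)$. Both $\pi$ and the groups $H^i(Y_{j-1};\pi)$ are finitely
generated over the principal ideal domain~$\Z_{(N)}$, whose proper quotients are
finite.

Let $\Gamma\subset\pi\otimes\Q$ be a lattice preserved by~$\theta$. The image of
$\pi$ lies between $e\Gamma$ and $e^{-1}\Gamma$ for some positive integer~$e$,
and $\theta$ permutes the finitely many lattices in this range. After passing to
a power, therefore, the action of $\theta$ on $\pi\otimes\Q$ comes from an
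automorphism $A$ of~$\pi$.

Let $S=A_*(h^*)^{-1}$, acting on $H^*(Y_{j-1};\pi)$. Since $\theta$ acts on
$(Y_j)_\Q$, the Postnikov invariant $\kappa\in H^{j+1}(Y_{j-1};\pi)$ is fixed by
$S$ modulo torsion. Thus $S$ permutes a finite coset containing~$\kappa$. As
$A_*$ and $h^*$ commute, passing to a further power gives $S\kappa=\kappa$.
Hence $h$ lifts to a self-equivalence $\tilde h$ of the principal fibration
$Y_j\to Y_{j-1}$, equivariant with respect to~$A$.

On $(Y_j)_\Q$, the map $\theta\tilde h^{-1}$ can be deformed to cover the
identity of the base, and it induces the identity on $\pi\otimes\Q$. Now
translations identify $K(\pi\otimes\Q,j)$, up to weak equivalence, with the
identity component of its own space of self-maps. So $\theta\tilde h^{-1}$ is
homotopic to the fibrewise translation $\tau_c$ by some class
$c\in H^j(Y_{j-1};\pi\otimes\Q)$. From
$\tau_c\tau_{c'}\simeq\tau_{c+c'}$ and
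$\tilde h\tau_c\tilde h^{-1}\simeq\tau_{Sc}$ we obtain
$$\theta^m\simeq\tau_{c_m}\tilde h^m,\quad\mbox{where}\enskip
c_m=c+Sc+\cdots+S^{m-1}c.$$
Let $\Gamma'$ be the image of $H^j(Y_{j-1};\pi)$ in
$H^j(Y_{j-1};\pi\otimes\Q)$, and choose a positive integer $e'$ with
$e'c\in\Gamma'$. The affine map $x\mapsto c+Sx$ permutes the finite set
$(e')^{-1}\Gamma'/\Gamma'$, so $c_m\in\Gamma'$ for some $m\geq1$. Then
$\tau_{c_m}$ comes from a self-equivalence of~$Y_j$, and hence so
does~$\theta^m$.
\end{proof}

\section{The growth of degree}
We can now combine the geometric and algebraic estimates.

\begin{thm}\label{main}
Let $M$ be a closed, oriented, simply connected Riemannian $n$-manifold, let
$1\leq k\leq n$, and let $\alpha_k$ be the rational number in
Proposition~\ref{programme}. For every $\epsilon>0$ there is $c>0$ such that
$$c\,L^{\alpha_k-\epsilon}\leq D_k(L)\leq L^{\alpha_k}
\quad\mbox{for all }L\geq1.$$
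\end{thm}
\begin{proof}
The upper bound is Proposition~\ref{upper} together with Lemma~\ref{forms}. The
identity map shows that $D_k(L)\geq1$. This gives the lower bound if
$\alpha_k=0$, and in any case allows us to suppose that $L$ is large.

If $\alpha_k>0$, choose a weighting that attains~(\ref{alpha}) and let $f$ be
given by Proposition~\ref{realisation}. Writing $r=r_k(f)$, we have
$$r=t^{\max_{j\geq k}(w_j/j)}>1\quad\mbox{and}\quad
\deg f=t^{w_n}=r^{\alpha_k}.$$
For any $\eta>0$, Theorem~\ref{iterates} provides $p$, $K$, and $g$ with
$$\deg g^m=r^{\alpha_kpm}\quad\mbox{and}\quad|g^m|_k\leq Kr^{(1+\eta)pm}.$$
Given $L\geq K$, take the largest $m$ for which the last expression is at
most~$L$. Then $D_k(L)\geq r^{-\alpha_kp}(L/K)^{\alpha_k/(1+\eta)}$, and it
remains to choose $\eta$ small.
\end{proof}

\begin{cor}
The flexible exponent of a closed simply connected manifold is~$\alpha_1$. It is
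rational and depends only on the complexified minimal model. The same exponent
governs the dilatation of area, that is, $\alpha_2=\alpha_1$.
\end{cor}
\begin{proof}
A map of non-zero degree has $|f|_1\geq1$, so the first statement follows from
Theorem~\ref{main}. The programme in Proposition~\ref{programme} can be read off
from $\cM\otimes{\mathbb{C}}$. It is the same for $k=1$ and $k=2$ because
$\Phi_1$ is empty.
\end{proof}

\subsection{Examples}
Let $M$ be the $S^3$-bundle over $S^2\times S^2$ obtained by pulling back the
Hopf bundle along a map of degree one. Its model has generators $x,y$ of degree
$2$ and three of degree~$3$, with differentials $x^2,xy,y^2$. Thus
$G={\mathrm{GL}}_2$. If $x$ and $y$ have weights $a$ and~$b$, then the weights on
cohomology are
$$H^2:\ a,\ b\qquad H^5:\ 2a+b,\ a+2b\qquad H^7:\ 2a+2b.$$
For $k\leq5$ the optimum is at $a=b=5/3$, whilst for $k\geq6$ the only upper
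constraint comes from~$H^7$. Hence
$$\alpha_1=\cdots=\alpha_5=20/3\quad\mbox{and}\quad\alpha_6=\alpha_7=7.$$
The value $20/3$ for Lipschitz maps appears in~\cite{BGM}.

For an example in which zero weights are unavoidable, let $W$ be an inflexible
simply connected manifold and let $M=W\times S^a$ with $a>\dim W$. Below degree
$a$, the cohomology of $M$ is that of~$W$. Realise any weighting by a map $f$ as
in Proposition~\ref{realisation}. The composite of $f$ with the inclusion and
projection of $W$ has non-zero degree, so the top class of $W$ must have weight
zero. By Poincar\'e duality, so does all of~$H^*(W;\Q)$. The cohomology in
degrees $a$ and above therefore has the single weight~$w_n$, which can be
positive. We conclude that
$$\alpha_k=\min\{j\geq\max\{k,a\}:H^j(M;\Q)\neq0\}.$$
Products of the identity of $W$ with self-maps of the sphere give only the
exponent $\max\{k,a\}$. They are not optimal when $k=a+1$, for instance.

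\medskip
\paragraph{\bf Remarks} The closest earlier work is~\cite{BGM}. The upper bound
there for non-formal manifolds also comes from the eigenvalues of an
automorphism of the minimal model, and the lower bounds also come from iterating
a cellular map. A related self-similar construction appears in~\cite{WY}. When
$k=1$ and the weights are positive, the maps constructed in \cite{BGM} lose only
a power of $\log L$, which is better than our~$L^\epsilon$. What
Theorem~\ref{main} adds is that the upper and lower exponents agree on every
closed simply connected manifold and for every~$k$.

The upper bound holds with constant $1$ for every metric. The loss in the lower
bound cannot always be removed: on a connected sum of four copies of
${\mathbb{CP}}^2$ one has $\alpha_1=4$ but $D_1(L)=o(L^4)$, by~\cite{BM,BGM}. We
have not determined the subpolynomial factor in general.

\end{document}
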